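\documentclass[10pt,a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\one{\mathbf{1}}
\def\dist{\operatorname{dist}}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title{A proof of the Lacey--Li conjecture on the\\ Lipschitz Kakeya maximal operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lacey and Li \cite{LL2} attached a Kakeya-type maximal operator to every Lipschitz vector field in the plane. They proved that it is of weak type $(2,2)$ and conjectured a bound for some exponent below $2$. We prove that it is bounded on $L^p$ for every $p>1$, with a norm that is polynomial in the reciprocal of the density parameter.
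\end{abstract}

\section{Statement of the main result}

Let $v:\R^2\to S^1$ be Lipschitz. For a rectangle $R$ of length $l(R)$ and width $w(R)\le l(R)$, let $EX(R)$ be the arc of length $w(R)/l(R)$ centered at the direction of its long side. For $0<\delta<1$ define
\begin{equation}
M_{v,\delta}f(z):=\sup_R\frac{\one_R(z)}{|R|}\int_R|f|,
\end{equation}
the supremum being taken over all rectangles with
\begin{equation}
l(R)\le (100\|v\|_{\rm Lip})^{-1},\qquad |R\cap v^{-1}(EX(R))|\ge\delta|R|.
\end{equation}
Lacey and Li introduced this operator in their work on the Hilbert transform along vector fields, and proved
\begin{thm}[\cite{LL0}, \cite{LL2}]\label{weak2}
$M_{v,\delta}$ maps $L^2$ to $L^{2,\infty}$ with norm $O(\delta^{-1/2})$.
\end{thm}
In \cite{LL0} they speculated that the operator is unbounded for $p<2$. Their later memoir poses the opposite statement as a principal conjecture.
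\begin{conj}[\cite{LL2}, Chapter 1]\label{conj}
For some $1<p<2$ and some $N<\infty$, the operator $M_{v,\delta}$ maps $L^p$ to $L^{p,\infty}$ with norm $O(\delta^{-N})$, for all $\delta$ and all Lipschitz $v$.
\end{conj}
They also state a weaker conjecture, for rectangles of one fixed width. We prove both, for all exponents.
\begin{thm}\label{main}
For every $p>1$ there are $C_p,N_p<\infty$ such that
\begin{equation}
\|M_{v,\delta}f\|_p\le C_p\,\delta^{-N_p}\|f\|_p
\end{equation}
for all $0<\delta<1$ and all Lipschitz $v:\R^2\to S^1$.
\end{thm}

\begin{rem}
Lacey and Li \cite{LL2} verified their conjecture under the sublevel set condition of Bourgain \cite{Bo}, which holds for analytic fields. Bateman \cite{Ba1} proved the fixed width version for fields of one variable; see also \cite{Ba3}. Simpler proofs of Theorem \ref{weak2} are in \cite{BT} (one variable) and \cite{DGTZ}. The recent preprint \cite{OA}, which proves Stein's conjecture on the Hilbert transform along Lipschitz fields in $L^2$, takes Theorem \ref{weak2} as an input. We use neither result. We make no claim about the maximal operator along line segments.
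\end{rem}

Our argument shares some features with Guo's proof \cite{Guo} of Bourgain's theorem. Guo splits each frequency annulus into the tiles of Lacey and Li \cite{LL1}. He then controls the tiles through the sublevel sets of the function that measures how far $v$ turns away from a given line. We also use tiles and such a function, but we have no hypothesis on the sublevel sets. What replaces it is that the \emph{level} sets for different angles are essentially disjoint, while each shorter rectangle crossing the line occupies a definite part of one of them.

This has two consequences. First, as the frequency grows, a rectangle separates from its shorter neighbors only a few times. This lets us group the rectangles into tiles whose energies are summable over all annuli. Second, at all but very few points, the directions of the tiles form a lacunary set of small order. On such a set there is almost square root cancellation.

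Finite order lacunarity goes back to \cite{NSW} and \cite{SS}, and the order we use is a variant of Bateman's splitting number \cite{Ba2}. Counting directions along lines and iterating over nested angular intervals also occur in \cite{OA}, where the gain comes instead from a Fourier inequality with constant one.\\

{\bf Notations:} Points of the plane are $z=(t,y)$. The letters $w,\alpha,\mu,n,N$ denote powers of $2$, and $\psi_w:=w^{-1}\psi(\cdot/w)$. Convolutions with functions of one variable act in $y$. $M$ is the one-dimensional Hardy--Littlewood maximal operator; on functions of two variables it acts in $y$. The \emph{three grids} are the usual shifted dyadic grids: every interval $I$ lies in an interval of length at most $3|I|$ from one of them. All Fourier cut-offs are taken in the Gevrey class of order $3/2$, so their kernels are $O(e^{-c|y|^{2/3}})$. Implicit constants never depend on $v,\delta,n,N$ or the family of rectangles. The standard facts we use on $M$, Carleson measures and BMO are in \cite[Chapters II--IV]{St}.

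\section{Reduction to a covering estimate}

By scaling, assume $\|v\|_{\rm Lip}\le1$ and $l(R)\le 1/100$. Rectangles with $w(R)\ge l(R)/100$ are controlled by the planar Hardy--Littlewood operator. For the others, it suffices to treat those meeting one disc of radius $1/100$. Rotate so that $v=(1,0)$ at its center. Then $u=v_2/v_1$ is $2$-Lipschitz on the tripled disc, and we extend it to the plane.

Each rectangle lies in a parallelogram of comparable area with two vertical sides, over an interval of length at most $1/32$ from one of the three grids. We treat one grid, and one of its intervals of length $1/32$, at a time. After an affine change of variables, and after changing $\delta$ by a constant factor, we are in the following situation. The function $u$ satisfies
\begin{equation}\label{lip}
|u(x,y)-u(x,y')|\le\tfrac1{16}|y-y'| .
\end{equation}
A \emph{tube} is a set $R=\{(t,y):t\in I_R,\ |y-\ell_R(t)|\le w_R\}$, where $I_R\subset[0,1)$ is dyadic and $\ell_R$ is affine with slope $\theta_R>0$. We call $|I_R|$ its length and put
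\begin{equation}
D_R(x):=|u(x,\ell_R(x))-\theta_R|,\qquad U_R:=\{x\in I_R: D_R(x)\le w_R/|I_R|\}.
\end{equation}
All our tubes satisfy $|U_R|\ge\delta|I_R|$; to arrange this, take $w_R$ to be a large constant times $w(R)$. The function $D_R$ is the analogue of the function $\omega_x$ in \cite{Bo}, \cite{Guo}.

Given finitely many tubes, we select as in \cite{CF}, \cite{LL2}. Go through the tubes in order of decreasing length. Select $R$ if for every $W\ge w_R$ the previously selected tubes $R'$ satisfy
\begin{equation}\label{sel}
\sum\big\{w_{R'}:\ I_{R'}\supset I_R,\ w_{R'}\le W,\ |\ell_{R'}-\ell_R|\le W\text{ on }I_R\big\}\le W.
\end{equation}
From now on only selected tubes are considered. Fix a smooth $\phi$ with $\one_{[-1,1]}\le\phi\le\one_{[-2,2]}$, and put
\begin{equation}
\phi_R(t,y):=\phi\Big(\frac{y-\ell_R(t)}{w_R}\Big),\qquad h:=\sum_R\one_{I_R}(t)\,\phi_R .
\end{equation}

\begin{prop}\label{cover}
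For every $2<q<\infty$ we have $\|h\|_q^q\lesssim\delta^{-C(q)}\|h\|_1$.
\end{prop}

This implies Theorem \ref{main}. Indeed $Mh\ge1/3$ on every tube, selected or not, so the union of all the tubes has measure $O(\|h\|_1)$. If $|f|$ has average at least $\lambda$ on each tube, then $\lambda\|h\|_1\lesssim\|f\|_p\|h\|_q$ with $q=p'$. This gives weak type $(p,p)$ for $1<p<2$, and we interpolate with $L^\infty$.

\section{Decomposition in frequency and in height}

Write $\mathcal A_wf(y)$ for the average of $f$ over $[y-w,y+w]$, and
\[
\Delta_wf(y):=\mathcal A_wf(y+w)-\mathcal A_wf(y-w).
\]

\begin{lem}\label{energy}
Let $f_i\ge0$ be integrable on $\R$, let $J_i$ be intervals of scales, and put $f^w:=\sum_{i:\,w\in J_i}f_i$. Then for $\lambda>0$,
\begin{equation}
\sum_w\int|\Delta_wf^w|^2\,\one_{\{\mathcal A_{2w}f^w\le\lambda\}}\lesssim\lambda\sum_i\|f_i\|_1 .
\end{equation}
\end{lem}
\noindent{\bf Proof of Lemma \ref{energy}:} We may assume that the $J_i$ are finite. The function $\Phi(a)=\lambda^2a/(\lambda+a)$ is concave, with $0\le\Phi'\le\lambda$, and $-\Phi''\gtrsim1$ on $[0,2\lambda]$. Since $\mathcal A_{2w}f(y)$ is the mean of the two numbers $\mathcal A_wf(y\pm w)$, the $w$-th term is at most a constant times $\int\Phi(\mathcal A_{2w}f^w)-\int\Phi(\mathcal A_wf^w)$. The sum of these differences is
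\[
\sum_w\int\big(\Phi(\mathcal A_{2w}f^w)-\Phi(\mathcal A_{2w}f^{2w})\big)\le\lambda\sum_w\|(f^w-f^{2w})_+\|_1\le\lambda\sum_i\|f_i\|_1.\quad\Box
\]

Fix $\psi$ with $\hat\psi$ supported in $\{1/2\le|\xi|\le2\}$ and $\sum_w\hat\psi(w\xi)=1$ for $\xi\neq0$. Then
\begin{equation}
\psi_w*f=\rho_w*\Delta_wf,\qquad\text{where }\hat\rho(\xi)=\xi\hat\psi(\xi)/(2i\sin^2\xi).
\end{equation}
Put $H_w:=\sup_{r\ge w}\mathcal A_rh$, the supremum being over real $r$. Then $|\psi_w*h|\lesssim H_w$. For every $t$ and every interval $Y$,
\begin{equation}\label{carl}
\sum_w\int_{\{H_w\le N\}}|\psi_w*h|^2dy\lesssim N\int h\,dy,\qquad
\sum_{w\le|Y|}\int_{Y\cap\{H_w\le N\}}|\psi_w*h|^2dy\lesssim N^2|Y|.
\end{equation}
To see the first bound, note that $H_w(y)\le N$ implies $\mathcal A_{2w}h(y')\lesssim2^jN$ for $|y-y'|\le2^jw$. Apply Lemma \ref{energy} with $\lambda\sim2^jN$ and use the decay of $\rho$. For the second, either the domain is empty or $\int_{3Y}h\lesssim N|Y|$. Apply the first bound to $h\one_{3Y}$; the rest of $h$ contributes $O(Nw/|Y|)$ pointwise.

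The rest of the paper proves the following improvement of \eqref{carl}.
\begin{prop}\label{key}
Given $A\ge1$ and $0<\epsilon<1$, there are $\gamma>0$ and $N_0$ such that for $N\ge\max(N_0,\delta^{-1/\gamma})$,
\begin{equation}
\sum_w\iint_{\{N<H_w\le2N\}}|\psi_w*h|^2\lesssim N^{\epsilon}\iint_{X}h+N^{-A}\|h\|_1,\qquad X:=\{Mh>N^{1-\epsilon}\}.
\end{equation}
\end{prop}

\noindent{\bf Proof of Proposition \ref{cover}:} Take $A=q$ and $\epsilon=1/(2q)$. Let $\tilde\psi$ have Fourier transform supported in an annulus and equal to $1$ on the support of $\hat\psi$. Put
\[
h^N:=\sum_w\tilde\psi_w*\big((\psi_w*h)\one_{\{N<H_w\le2N\}}\big).
\]
The Carleson condition in \eqref{carl} gives $\|h^N(t,\cdot)\|_{BMO}\lesssim N$. We combine this with $\|f\|_q^q\lesssim\|f\|_{BMO}^{q-2}\|f\|_2^2$ and $\iint_Xh\lesssim N^{-(1-\epsilon)(q-1)}\|h\|_q^q$. For $N$ as in Proposition \ref{key} we obtain
\[
\|h^N\|_q^q\lesssim N^{-1/2}\|h\|_q^q+N^{-2}\|h\|_1 .
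\]
By \eqref{carl}, the same argument bounds the $q$-th power of the norm of $\sum_{N<N_1}h^N$ by $CN_1^{q-1}\|h\|_1$. Take $N_1$ to be a large constant times $\delta^{-1/\gamma}$, sum over $N$, and absorb $\|h\|_q$, which is finite. $\Box$\\

We now fix $A$ and $\epsilon$, and put
\[
A_1:=10A+10,\qquad\epsilon_1:=\epsilon/(100A_1).
\]
Four more parameters are chosen in this order, each depending on the previous ones:
\begin{itemize}
\item $C_1$ is the constant of Proposition \ref{annulus}, which depends only on $A_1$ and $\epsilon_1$;
\item $\eta>0$ is so small that $C_1^{10\eta}\le2^{\epsilon_1}$;
\item $\beta>0$ is small, and then $\gamma>0$ is much smaller.
\end{itemize}
Finally $N$ is large in terms of all of these, $\delta\ge N^{-\gamma}$, and $n\ge N$.

\section{Geometric properties of tubes}

For two tubes put $d(R,R'):=\sup_{[0,1]}|\ell_R-\ell_{R'}|$. We say that $R'$ is \emph{transverse to $R$ at angle} $a=|\theta_R-\theta_{R'}|$ if
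\begin{equation}
d(R,R')\le4a\quad\text{and}\quad 50w_{R'}\le a|I_{R'}|.
\end{equation}
In that case \eqref{lip} gives $|u(x,\ell_R(x))-\theta_{R'}|\le a/50+a/4$ on $U_{R'}$. Hence, if $\alpha\le a<2\alpha$,
\begin{equation}\label{level}
U_{R'}\subset E_\alpha(R):=\{x\in\R:\alpha/2\le D_R(x)\le4\alpha\}.
\end{equation}
This observation is also the heart of Theorem \ref{weak2}. Each point lies in at most four of the sets $E_\alpha(R)$.

We say that $R$ \emph{sees} $\alpha$ at time $t$ if $M(\one_{E_\alpha(R)\cap n^{2\gamma}I_R})(t)\ge n^{-3\gamma}$. Let $\kappa_n(R,t)$ be the number of such $\alpha$. By \eqref{level}, $R$ sees $\alpha$ at time $t$ whenever some $R'$ is transverse to $R$ at an angle in $[\alpha,2\alpha)$ and
\begin{equation}\label{sees}
|I_{R'}|\le|I_R|,\qquad \dist(t,I_{R'})\lesssim n^\gamma|I_{R'}|,\qquad\dist(t,I_R)\lesssim n^\gamma|I_R|.
\end{equation}

\begin{lem}\label{kappa}
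$\int_{\{\kappa_n>n^{7\gamma}\}}\kappa_n(R,t)\,dt\le n^{-A_1}|I_R|$.
\end{lem}
\noindent{\bf Proof of Lemma \ref{kappa}:} We have $\kappa_n\le n^{6\gamma}\sum_\alpha(M\one_{E_\alpha\cap n^{2\gamma}I_R})^2$. The Fefferman--Stein vector-valued inequality gives $\int\kappa_n^r\lesssim_r n^{6\gamma r+2\gamma}|I_R|$. Take $r$ large. $\Box$\\

The next notion records a sequence of abrupt changes in the sublevel sets of $D_R$. Let $m:=\lceil\eta\log_2n\rceil$, and let $m_0$ be the number of powers of $1+\beta$ in $[n^{-3\gamma},1]$. Since $\gamma$ is small, $m_0\le m/2$.

\begin{defi}\label{defchain}
A \emph{chain} for $R$ consists of intervals $J_0\supset\dots\supset J_m$ from one of the three grids, with $I_R\subset J_0$ and $|J_0|\le n^{2\gamma}|I_R|$, powers $\alpha_1,\dots,\alpha_m$ of $2$ with $\alpha_i\ge16\alpha_{i-1}$, and powers $n^{-3\gamma}\le b_1\le\dots\le b_m\le1$ of $1+\beta$, such that for $1\le i\le m$
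\begin{align}
|E_{\alpha_i}(R)\cap J_i|&\ge b_i|J_i|,\label{ch1}\\
|\{D_R\le4\alpha_i\}\cap J|&\le(1+\beta)b_i|J|\quad\text{for all grid intervals }J_i\subset J\subset J_0.\label{ch2}
\end{align}
The tube $R$ is \emph{$n$-exceptional} at time $t$ if $\kappa_n(R,t)>n^{7\gamma}$, or if $t\in J_m$ for some chain. Otherwise it is \emph{$n$-regular} at time $t$.
\end{defi}

\begin{lem}\label{exc}
The set of times at which $R$ is $n$-exceptional has measure at most $2n^{-A_1}|I_R|$.
\end{lem}
\noindent{\bf Proof of Lemma \ref{exc}:} By Lemma \ref{kappa} we only need to treat chains. Fix $J_0$ and the sequence $(b_i)$. For $i=1,\dots,m$ in turn, enlarge $J_i$ to the largest grid interval in $J_{i-1}$ that contains it and satisfies \eqref{ch1}. The result is still a chain.

Suppose that $J_{i-1}$ and $\alpha_{i-1}$ are given. For each $\alpha_i$, the possible $J_i$ are disjoint. By \eqref{ch2} with $J=J_{i-1}$, all the possible sets $E_{\alpha_i}\cap J_{i-1}$ lie in one set of measure at most $(1+\beta)b_i|J_{i-1}|$. For $i\ge2$ this set also contains $E_{\alpha_{i-1}}\cap J_{i-1}$, which is disjoint from them. Therefore, with $b_0:=0$,
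\[
\sum_{\alpha_i,J_i}|J_i|\le\frac4{b_i}\big((1+\beta)b_i-b_{i-1}\big)|J_{i-1}| .
\]
The factor is at most $8$ in general. It equals $4\beta$ when $b_i=b_{i-1}$, which happens for at least $m/2$ indices. There are at most $2^{m+m_0}$ sequences $(b_i)$, and the possible $J_0$ have total length $O(n^{2\gamma}|I_R|)$. So the measure in question is $O(n^{2\gamma}(32\sqrt\beta)^m|I_R|)$, which suffices for small $\beta$. $\Box$

\begin{defi}
A \emph{window} is a dyadic interval of slopes. Two windows are \emph{separated} if their distance is at least $100$ times the length of each. The \emph{order} of a finite family of windows is defined recursively. The empty family has order $0$, and a nonempty family has order at least $1$. A family has order at least $k+1$ if there are two separated windows, each of which contains a subfamily of order at least $k$ $(k\ge1)$.
\end{defi}

\begin{lem}\label{order}
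Let $t\in[0,1]$, $y\in\R$, and let $\mathcal W$ be a finite family of windows. Suppose that for each $\omega\in\mathcal W$ there is a tube $R$, $n$-regular at time $t$, with
\[
\theta_R\in\omega,\quad w_R\le|\omega||I_R|,\quad|\ell_R(t)-y|\lesssim n^\gamma|\omega|,\quad\dist(t,I_R)\lesssim n^\gamma|I_R|.
\]
Then the order of $\mathcal W$ is at most $10\eta\log_2n$.
\end{lem}
\noindent{\bf Proof of Lemma \ref{order}:} If the order is $\sigma$, there is a complete binary tree of windows of depth $\sigma-1$ with the following properties. The two children of a node are separated and contained in it, and each leaf contains a member of $\mathcal W$. Let $a_\nu$ be the distance between the children of $\nu$. It drops by a factor of at least $100$ in each generation.

Delete the last $\lceil\gamma\log_2n\rceil$ generations, and call the remaining depth $d$. To each new leaf attach the tube $R$ of one member of $\mathcal W$ lying in an original leaf below it. Let $J_R$ be an interval from one of the three grids with $J_R\supset I_R\cup\{t\}$ and $|J_R|\le\min(3,Cn^\gamma|I_R|)$. We keep at least a third of the leaves, for which the grid is the same.

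\emph{Step 1: comparing the functions $D_R$.} For $|x-t|\le3$, let $\vartheta(x)$ be the unique solution of $\vartheta=u(x,y+(x-t)\vartheta)$. Suppose that $R$ is attached to $\nu$ or to a leaf below $\nu$. By \eqref{lip} and the deletion,
\[
\big|D_R-|\vartheta-\theta_R|\big|\le\tfrac15|\vartheta-\theta_R|+\tfrac1{100}a_\nu,\qquad D_R\le\tfrac1{100}a_\nu\ \text{ on }U_R .
\]
Let $Q_\nu$ be the set of $x$ with $|x-t|\le3$ for which $\vartheta(x)$ is within $10a_\nu$ of the midpoint of the gap between the children of $\nu$. These sets decrease along the tree. Let $\alpha_\nu\le a_\nu<2\alpha_\nu$. On $[t-3,t+3]$ we have
\begin{equation}\label{Q}
U_R\subset\{D_R\le4\alpha_\nu\}\subset Q_\nu,\qquad Q_{\nu'}\subset E_{\alpha_\nu}(R),
\end{equation}
where $\nu'$ is any node contained in the child of $\nu$ that does not contain $\theta_R$.

\emph{Step 2: ordering the lengths.} A \emph{state} is a node $\nu$ together with a nonempty set $\mathcal L$ of leaves below it. Its weight is $|\mathcal L|(2/3)^k$, where $k$ is the height of $\nu$. We always replace a state by the heaviest one obtained by passing to a descendant of $\nu$ (possibly $\nu$ itself) and the part of $\mathcal L$ below it.

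If the weight then exceeds $1$, the node is not a leaf. Each child carries at most two thirds of $\mathcal L$, hence at least one third. Compare the medians of $|J_R|$ in the two children. Keep the longer half of the leaves in the child with the larger median, and the shorter half in the other. This gives a \emph{long} and a \emph{short} successor, each with at least a quarter of the weight. Every $J_R$ of the long successor contains every $J_R$ of the short one. The initial weight is at least $(4/3)^d/3$, so we obtain a binary tree of states of depth $d'\ge d/5-2$.

\emph{Step 3: finding a chain.} For a state $(\nu,\mathcal L)$, consider the grid intervals $J$ lying between the smallest and the largest $J_R$ of $\mathcal L$. Let $b$ be the maximum of $|Q_\nu\cap J|/|J|$ over them, rounded down to a power of $1+\beta$. It does not increase when we pass to a successor, and $b\ge n^{-3\gamma}$ by \eqref{Q}.

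Walk down the tree of states. If the short successor has a smaller $b$ than the current state, go there. Otherwise mark the current state and go to the long successor. At least $d'-m_0$ states are marked. Let $R$ be a tube of the final state, and list the marked states from the last to the first. For the $i$-th one, let $\alpha_i=\alpha_\nu$ and $b_i=b$, and let $J_i$ attain the maximum for its short successor. Put $J_0=J_R$.

By Step 2 the $J_i$ decrease, and they all contain $t$. By \eqref{Q} they satisfy \eqref{ch1} and \eqref{ch2}. As $R$ is $n$-regular at time $t$, fewer than $m$ states were marked. Hence $d'\le3m/2$, and the lemma follows. $\Box$

\section{Estimate on each frequency annulus}

\subsection{Time-frequency decomposition of $\psi_w*h$}

By monotone convergence we may restrict $w$ to a finite range. Put $L:=N^{A_1}$. Let $\mathcal G(R,\alpha)$ be the set of tubes $R'$ such that, with $a=|\theta_R-\theta_{R'}|$,
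\[
|I_{R'}|\le|I_R|,\qquad\alpha\le a<2\alpha,\qquad d(R,R')\le2a,\qquad100w_{R'}\le\alpha|I_{R'}| .
\]
These tubes are transverse to $R$. For $t\in I_R$ define
\begin{equation}\label{alpha}
\alpha(R,t,w):=\min\{\alpha:\ t\in3I_{R'}\text{ and }\alpha|I_{R'}|\ge Lw\text{ for some }R'\in\mathcal G(R,\alpha)\}.
\end{equation}
This is the angle to the nearest shorter tube that can be told apart from $R$ at width $w$. If there is no such tube, we use one fixed large value $\alpha_\infty$, chosen so that $\alpha_\infty|I_R|\ge Lw$ and $\theta_R<2^{-20}\alpha_\infty$ for all $R$ and $w$. For a window $\omega$, let $\chi_{R,\omega,w}(t)$ be the indicator of
\[
t\in I_R,\qquad w_R\le N^\gamma w,\qquad\theta_R\in\omega,\qquad\alpha(R,t,w)=2^{20}|\omega| .
\]
Write $T:=w/|\omega|$. Three properties follow directly from the definition.
\begin{enumerate}
\item[(P1)] $\chi_{R,\omega,w}$ is constant on dyadic intervals of length $T$. Unless it vanishes identically, $T\le2^{20}|I_R|/L$.
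\item[(P2)] For fixed $R,t,\omega$, the scales $w$ with $\chi_{R,\omega,w}(t)=1$ form an interval, because \eqref{alpha} is monotone in $w$.
\item[(P3)] For fixed $R,t$, this interval is nonempty for at most $\kappa_N(R,t)+1$ windows.
\end{enumerate}
Put $h_{\omega,w}:=\sum_R\chi_{R,\omega,w}\phi_R$. We regard $\phi_R$ as the superposition of the lines $\ell_R+r$ with weight $\phi(r/w_R)\,dr$, and write $d\ell$ for the resulting measure on the lines of all tubes.

A \emph{tile} of width $w$ with window $\omega_s=\omega$ is a parallelogram
\[
s=\{(t,y):t\in I_s,\ y-c_\omega t\in Y_s\},
\]
where $c_\omega$ is the center of $\omega$, and $I_s$, $Y_s$ are dyadic intervals of lengths $T$ and $w$. The \emph{lines of $s$} are the lines that come within vertical distance $2w$ of $s$ and belong to tubes with $\chi_{R,\omega,w}=1$ on $I_s$. Let $w\,\mathfrak m_s$ be their total weight. We discard tiles with $\mathfrak m_s=0$. On $s$ we have $\mathcal A_{2w}h_{\omega,w}\le\mathfrak m_s$, and $\Delta_wh_{\omega,w}$ depends only on the lines of $s$.

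Let $\hat k$ be equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define
\begin{gather}
g_s:=\one_s\,\Delta_wh_{\omega,w},\qquad e_s^2:=\frac1{|s|}\iint g_s^2,\qquad
d_s(t,y):=\frac{\dist(t,I_s)}T+\frac{\dist(y-c_\omega t,Y_s)}w,\notag\\
F_s(t,y):=\iint k_T(\tau)\rho_w(r-c_\omega\tau)\,g_s(t-\tau,y-r)\,dr\,d\tau .
\end{gather}
Then $|F_s|\lesssim e_s\exp(-c\,d_s^{2/3})$, and $\hat F_s(\zeta,\xi)$ is supported where
\begin{equation}\label{sector}
1/2\le w|\xi|\le2,\qquad|\zeta+c_\omega\xi|\le2/T .
\end{equation}

\begin{lem}\label{error}
There are functions $\mathcal B_w\ge0$ with $\sum_w\|\mathcal B_w\|_1\lesssim N^{1-A_1}\|h\|_1$ such that, summing over the tiles of width $w$,
\begin{equation}\label{err}
\Big|\psi_w*h-\sum_sF_s\Big|\le\mathcal B_w,\qquad\sum_s\mathfrak m_s(1+d_s)^{-10}\lesssim H_w+\mathcal B_w .
\end{equation}
\end{lem}
\noindent{\bf Proof of Lemma \ref{error}:} Let $P(y)=(1+|y|)^{-2}$ and $\tilde\chi(t)=\int|\chi(t-T\tau)-\chi(t)|(1+|\tau|)^{-3}d\tau$. Take $\mathcal B_w$ to be a large constant times
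\[
\sum_{R:\,w_R>N^\gamma w}\one_{I_R}|\psi_w*\phi_R|+\sum_{R,\omega}\tilde\chi_{R,\omega,w}\,P_w*\phi_R .
\]
The sum of the $F_s$ with window $\omega$ is the average, against $k_T$, of the translates of $\psi_w*h_{\omega,w}$ in the direction $(1,c_\omega)$. This averaging reproduces $\psi_w(y-\ell(t))$ exactly when $\ell$ has slope in $\omega$. So only the variation of $\chi$ in $t$ causes an error, and the first inequality follows.

For the second, note that a line belongs to $O(1)$ tiles over each $I_s$, and that it satisfies $|y-\ell(t)|\lesssim w(1+d_s(t,y))$ for those. Now use $\sum_\omega\chi_{R,\omega,w}\le\one_{I_R}$.

It remains to bound the norms. The first sum in $\mathcal B_w$ is harmless, since $\|\psi_w*\phi_R(t,\cdot)\|_1\lesssim_j(w/w_R)^jw_R$ for every $j$. For the second sum, $\|\tilde\chi\|_1$ is at most $CT$ times the number of jumps of $\chi$.

For each $\alpha$, consider the maximal intervals $I'\subset5I_R$ among the $I_{R'}$ with $R'\in\mathcal G(R,\alpha)$. By \eqref{level}, their lengths summed over all $\alpha$ are $O(\delta^{-1}|I_R|)$. A jump of $\alpha(R,\cdot,w)$ inside $I_R$ occurs at an endpoint of $3I'$ for such an interval with $\alpha|I'|\ge Lw$, where $\alpha$ is the smaller of the two values. It affects two windows, both with $T\le2^{20}w/\alpha$. Summing over $w\le\alpha|I'|/L$ gives $O(|I'|/L)$. The endpoints of $I_R$ are charged in the same way to an interval attaining \eqref{alpha}, or cost $O(|I_R|/L)$ when the value is $\alpha_\infty$. The total is $O(|I_R|/(\delta L))$. $\Box$

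\subsection{The tiles near a typical point}

Let $\mathcal S_\mu$ be the set of tiles with $\mu/2<\mathfrak m_s\le\mu$. For this class we always take
\[
n:=N\max(\mu,1/\mu).
\]
A tile is \emph{near} $z$ if $d_s(z)\le n^\gamma$. It is \emph{close} to a slope $\theta$ if $\dist(\theta,\omega_s)<200|\omega_s|$.

Let $h_n(t,\cdot)$ be the sum of $\phi_R(t,\cdot)$ over the tubes that are $n$-exceptional at time $t$. Put $O:=\bigcup_{n\ge N}\{Mh_n>n^{-3}\}$. By Lemma \ref{exc},
\begin{equation}\label{O}
|O|\lesssim N^{3-A_1}\|h\|_1 .
\end{equation}

\begin{lem}\label{typical}
Let $z=(t,y)$ with $t\in[0,1]$, and suppose that $\{t\}\times(y-w,y+w)\not\subset O$. Consider the tiles in $\mathcal S_\mu$ of width $w$ that are near $z$.
\begin{enumerate}
\item[(a)] Their windows form a family of order at most $10\eta\log_2n$.
\item[(b)] There are no such tiles if $\mu>N^{20\gamma}$.
\item[(c)] For every $\theta$, at most $n^{10\gamma}$ of them are close to $\theta$.
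\end{enumerate}
\end{lem}
\noindent{\bf Proof of Lemma \ref{typical}:} At time $t$, the lines of such a tile $s$ pass within $O(n^\gamma w)$ of $y$. Those belonging to exceptional tubes therefore have weight $O(n^{\gamma-3}w)$. Since $\mu\ge1/n$, at least half of the weight of $s$ comes from tubes that are $n$-regular at time $t$. We call these the regular tubes of $s$. By (P1) we have $|\omega_s|\ge N^\gamma w/|I_R|$ for each of them, so they satisfy the hypotheses of Lemma \ref{order}. This proves (a).

(b) Let $W=CN^\gamma w$. The regular tubes of $s$ have $w_R\le W$, and their center lines are within $W$ of each other on $I_s$. Let $R_*$ be the longest one. For each of the others put $a=|\theta_R-\theta_{R_*}|\le|\omega_s|$. We must have $a|I_R|<2Lw$, since otherwise $R$ would force $\alpha(R_*,\cdot,w)\le a$ on $I_s$.

The tubes with $a|I_R|\le50W$ have total width $O(W)$, by \eqref{sel} applied to the last one selected. The remaining tubes are transverse to $R_*$. By \eqref{sees}, their angles $a$ lie in at most $n^{7\gamma}$ dyadic ranges. Each range allows $O(\log L)$ intervals $I_R\supset I_s$.

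Fix one such interval $I$. If $U_R\cap U_{R'}\ne\emptyset$, then \eqref{lip} gives $|\theta_R-\theta_{R'}|\le3W/|I|$. So the tubes over $I$ fall into at most $1/\delta$ groups, each with slopes within $6W/|I|$ of each other. Each group has total width $O(W)$ by \eqref{sel}. Altogether $\mu\lesssim N^\gamma n^{7\gamma}\delta^{-1}\log L$. Thus $\mu\le n^{10\gamma}$, which gives (b).

(c) For each window length there are $O(n^{2\gamma})$ tiles near $z$ and close to $\theta$. So it suffices to prove $j_0\le2n^{7\gamma}+2$ for any such tiles $s_1,\dots,s_{j_0}$ whose windows satisfy $|\omega_{i+1}|\le n^{-3\gamma}|\omega_i|$ and $\alpha_i:=2^{20}|\omega_i|\ne\alpha_\infty$.

Pick a regular tube $R_i$ of $s_i$ and a time $t_i\in I_{s_i}$. Pick $R_i'$ attaining \eqref{alpha} for $(R_i,t_i,w)$. With $T_i=w/|\omega_i|$,
\[
|t-t_i|\le2n^\gamma T_i,\qquad T_i\le|I_{R_i'}|\le|I_{R_i}|,\qquad d(R_i,R_j)\le|\theta_{R_i}-\theta_{R_j}|+Cn^\gamma w .
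\]
Also $|\omega_i|\ge n^{3\gamma}w$ for $i<j_0$, and $|\theta_{R_i}-\theta_{R_j}|\le402|\omega_i|$ for $i<j$. It follows that
\begin{equation}\label{obs}
\text{if $i<j$ and $|I_{R_i}|\le|I_{R_j}|$, then $R_j$ sees an angle $\sim\alpha_i$ at time $t$,}
\end{equation}
because $R_i'$ is transverse to $R_j$ and \eqref{sees} holds.

By \eqref{obs} with $j=j_0$, at most $n^{7\gamma}$ indices $i<j_0$ have $|I_{R_i}|\le n^{2\gamma}T_i$. Discard them, and discard $j_0$. Let $R_j$ be the longest remaining tube. We claim that it sees an angle $\sim\alpha_i$ for every remaining $i\ne j$; this finishes the proof.

For $i<j$ the claim is \eqref{obs}. Let $i>j$, and put $a=|\theta_{R_i}-\theta_{R_j}|\le402|\omega_j|$. We have $t_j\in3I_{R_i}$, since $|t_i-t_j|\le4n^\gamma T_i$. If $a\ge2\alpha_i$, then $R_i$ would force $\alpha(R_j,t_j,w)\le a<\alpha_j$, which is impossible. If $\alpha_i/4\le a<2\alpha_i$, then $R_i$ is transverse to $R_j$. If $a<\alpha_i/4$, then $R_i'$ is transverse to $R_j$. In both cases the angle is $\sim\alpha_i$ and \eqref{sees} holds. $\Box$

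\subsection{Cancellation among tiles of small order}

This subsection does not involve the vector field. The constants $C,c$ in it are absolute.

\begin{prop}\label{annulus}
There is $C_1$, depending only on $A_1$ and $\epsilon_1$, such that the following holds for $0<\gamma<1/100$ and all sufficiently large $n$. Let $\mathcal S$ be a finite set of tiles of width $w$, and let $K\ge1$. Let $Z$ be a set of points $z$ at which
\begin{enumerate}
\item[(i)] $\sum_{s\in\mathcal S}(1+d_s(z))^{-10}\le n^{3/2}$;
\item[(ii)] for every $\theta$, at most $K$ tiles near $z$ are close to $\theta$;
\item[(iii)] the windows of the tiles near $z$ form a family of order at most $\sigma$.
\end{enumerate}
Then
\begin{equation}\label{ann}
\iint_Z\Big|\sum_{s\in\mathcal S}F_s\Big|^2\le n^{\epsilon_1}C_1^\sigma K\sum_{s\in\mathcal S}e_s^2\,\big|Z\cap\{d_s\le n^\gamma\}\big|+n^{-A_1}\sum_{s\in\mathcal S}e_s^2|s| .
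\end{equation}
\end{prop}

The proof uses an iterated good-$\lambda$ inequality in the spirit of \cite{CWW}.

\begin{lem}\label{goodl}
Let $J$ be a dyadic interval of length $2^{-k_0}$. For $k\ge k_0$, let $G_k$ be functions on $\R$ with values in a Hilbert space, finitely many of them nonzero. Suppose that
\[
2^k\|G_k\|+\|G_k'\|+2^{-k}\|G_k''\|\le\Lambda_k,\qquad\Lambda_k(\tau)\le C\Lambda_k(\tau')\ \text{ for }|\tau-\tau'|\le2^{-k}.
\]
Put $\Sigma_k=\sum_{j\le k}G_j'$ and $S_k^2=\sum_{j\le k}\Lambda_j^2$. Let $\epsilon_2$ be small, and let $\lambda_1,\dots,\lambda_r>0$ satisfy $\lambda_{i+1}\ge8\lambda_i$. Then the set of $\tau\in J$ such that for every $i$ there is $k$ with
\[
\|\Sigma_k(\tau)\|\ge\lambda_i,\qquad S_k(\tau)\le\epsilon_2\lambda_i
\]
has measure at most $(Ce^{-c/\epsilon_2})^r|J|$.
\end{lem}
\noindent{\bf Proof of Lemma \ref{goodl}:} On a dyadic interval $I$ of length $2^{-k}$, the function $S_k$ is constant up to a factor $C$, and $\Sigma_k$ oscillates by $O(S_k)$. Take the maximal dyadic $I\subset J$ with $\sup_I\|\Sigma_k\|\ge\lambda_i$. Let $\mathcal I_i$ consist of those among them with $\inf_IS_k\le\epsilon_2\lambda_i$. Our set is covered by each $\mathcal I_i$. By maximality, $\lambda_i/2\le\|\Sigma_k\|\le2\lambda_i$ on each $I\in\mathcal I_i$.

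An interval of $\mathcal I_{i+1}$ that meets $I'\in\mathcal I_i$ is contained in $I'$. If $|I'|=2^{-k'}$, then on that interval
\begin{equation}\label{inc}
\|\Sigma_k-\Sigma_{k'}\|\ge\lambda_{i+1}/4,\qquad S_k\le C\epsilon_2\lambda_{i+1} .
\end{equation}
It suffices to show that \eqref{inc} holds for some $k$ only on a fraction $Ce^{-c/\epsilon_2}$ of $I'$. (For $\mathcal I_1$, argue in the same way with $I'=J$ and the empty sum.)

Using a smooth partition of unity, write $G_j'=\sum_{|I|=2^{-j}}a_I$ with $a_I=(G_j\varphi_I)'$ supported in $3I$. Keep only the atoms with $j>k'$ for which $3I$ contains a point of $I'$ where $S_j\le C\epsilon_2\lambda_{i+1}$. This does not change the sums in \eqref{inc}. The square function of the remaining atoms is $O(\epsilon_2\lambda_{i+1})$ everywhere, as one sees by looking at the smallest atom present at a point.

The atoms are smooth and have mean zero, so they are almost orthogonal. Hence their sum $f$ satisfies $\|f\|_{BMO}+|I'|^{-1/2}\|f\|_2\lesssim\epsilon_2\lambda_{i+1}$. The partial sum up to level $k$ differs by $O(\epsilon_2\lambda_{i+1})$ from the average of $f$ over the dyadic interval of length $2^{-k}$. The John--Nirenberg inequality and the dyadic maximal inequality finish the proof. $\Box$\\

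\noindent{\bf Proof of Proposition \ref{annulus}:} Rescale so that $w=1$. Put $F=\sum_{\mathcal S}F_s$, and for a window $B$ put $F_B=\sum_{\omega_s\subset B}F_s$.

\emph{Step 1: local norms.} For $z=(t,y)$ define
\begin{align*}
\Omega_B(\tau,r)&:=\exp\Big(-\sqrt{|B||\tau|}-\sup_{\theta\in B}\sqrt{|r-\theta\tau|}\Big),\\
\|f\|_B&:=\sup_\tau\|f(t+\tau,y+\cdot)\,\Omega_B(\tau,\cdot)\|_{L^2},\qquad\Lambda_B:=\|F_B\|_B .
\end{align*}
We will use four facts. First, $\|f\|_B\le\|f\|_{B'}$ if $B'\subset B$. Second, moving $z$ by $(\tau,r)$ changes $\|f\|_B$ by a factor of at most $\Omega_B(\tau,r)^{-1}$. Third, $\|F_s\|_{\omega_s}\lesssim e_se^{-c\sqrt{d_s(z)}}$. Fourth, $|F_B(z)|\lesssim\Lambda_B$, because $F_B$ is band-limited in $y$.

The \emph{Whitney windows} of a slope $\theta$ are the maximal windows $Q$ with $\dist(\theta,Q)\ge200|Q|$. There are $O(1)$ of each length. On each side of $\theta$, their lengths increase with the distance. Every tile is either close to $\theta$ or has its window in one of them. Put
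\[
f_Q(\tau):=F_Q(t+\tau,y+\theta\tau+\cdot)\in\mathcal H:=L^2(e^{-2\sqrt{|r|}}dr).
\]
By \eqref{sector}, $f_Q$ has Fourier support in $98|Q|\le|\zeta|\le810|Q|$. Also $\|f_Q(\tau)\|\le e^{C\sqrt{|Q||\tau|}}\Lambda_Q$. Convolving with Gevrey kernels, we get $f_Q=G_Q'$ with
\begin{equation}\label{bern}
|Q|\|G_Q(\tau)\|+\|G_Q'(\tau)\|+|Q|^{-1}\|G_Q''(\tau)\|\lesssim e^{C\sqrt{|Q||\tau|}}\Lambda_Q .
\end{equation}
Now let $\theta\in B$. Then $\Omega_B(\tau,r+\theta\tau)\le e^{-\sqrt{|B||\tau|}-\sqrt{|r|}}$. By \eqref{bern}, replacing $f_Q(\tau)$ by $f_Q(0)$ in $\|F_B\|_B$ costs $O(\Lambda_Q|Q|/|B|)$ if $|Q|/|B|$ is small. For the $O(1)$ other Whitney windows in $B$ it costs at most $2\Lambda_Q$. Therefore
\begin{equation}\label{freeze}
\Lambda_B\le\Big\|\sum_{Q\subset B}f_Q(0)\Big\|+C\Big(\sum_{Q\subset B}\Lambda_Q^2\Big)^{1/2}+\sum_{\substack{\omega_s\subset B\\ s\text{ close to }\theta}}\|F_s\|_{\omega_s}.
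\end{equation}

\emph{Step 2: small terms.} Fix $z\in Z$. By (i), at most $n^2$ tiles are near $z$. Let $e_*$ be the largest $e_s$ among them ($0$ if there are none). Let $\mathcal T$ be the sum of $\|F_s\|_{\omega_s}$ over all other tiles. Then $|F(z)|\lesssim n^2e_*+\mathcal T$.

By (i) and Cauchy--Schwarz, $\mathcal T^2\lesssim n^{3/2}\sum_{d_s>n^\gamma}e_s^2e^{-c\sqrt{d_s}}$. So the points where $\mathcal T\ge n^{-10}e_*$ are accounted for by the last term of \eqref{ann}. From now on assume $\mathcal T<n^{-10}e_*$.

Call $s$ \emph{significant} if it is near $z$ and $e_s\ge n^{-12}e_*$. Let $\mathfrak r(B)$ be the sum of $\|F_s\|_{\omega_s}$ over the non-significant tiles with $\omega_s\subset B$. Let $\mathfrak r\lesssim n^{-10}e_*$ be the same sum over all non-significant tiles. Put
\[
\mathcal E(B):=\mathfrak r\,\mathfrak r(B)+\sum_{s\text{ significant},\ \omega_s\subset B}(e_s^2+n^{-2}e_*^2).
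\]
This is superadditive over disjoint subwindows, and $\mathcal E(B)\lesssim\sum_{s\text{ near }z}e_s^2$. Let $\sigma(B)$ be the order of the family of significant windows in $B$.

Put $\Theta_j:=Kn^{\epsilon_1/2}C_1^{-j}$. Let $m_1\sim\epsilon_1\log n/\log C_1$ be the largest index with $\Theta_{m_1}\ge C_1K$. For $j\le m_1$, call $B$ \emph{$j$-large} if
\[
\Lambda_B^2>\Theta_jC_1^{\sigma(B)}\mathcal E(B).
\]
Such a window contains a significant window, since otherwise $\Lambda_B^2\le\mathfrak r(B)^2\le\mathcal E(B)$.

If no window is $0$-large, then $|F(z)|^2\lesssim Kn^{\epsilon_1/2}C_1^\sigma\sum_{s\text{ near }z}e_s^2$. This gives the first term of \eqref{ann}. It remains to treat the points that have a $0$-large window.

\emph{Step 3: a nested sequence of windows.} Let $B_0$ be a minimal $0$-large window. Given a minimal $j$-large window $B_j$ with $j<m_1$, let $B_j'$ be a shortest $(j+1)$-large window in $B_j$ with $\sigma(B_j')=\sigma(B_j)$. Then let $B_{j+1}\subset B_j'$ be a minimal $(j+1)$-large window. Put
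\[
\lambda_j^2:=\Theta_jC_1^{\sigma(B_j)}\mathcal E(B_j).
\]
Then $\lambda_{j+1}^2\le\lambda_j^2/C_1$ and $e_*/n\le\lambda_j<\Lambda_{B_j}\lesssim n^2e_*$.

Choose a significant tile $s$ with $\omega_s\subset B_{m_1}$ and $|\omega_s|$ minimal. Let $\theta$ be the center of $\omega_s$. We claim that for $j<m_1$ the Whitney windows of $\theta$ satisfy
\begin{equation}\label{square}
\sum_{Q\subset B_j}\Lambda_Q^2\le\lambda_j^2/C_1 .
\end{equation}
It is enough to show $\Lambda_Q^2\le\Theta_{j+1}C_1^{\sigma(B_j)}\mathcal E(Q)$ for each $Q\subset B_j$. If $\sigma(Q)<\sigma(B_j)$, this holds because $Q$ is not $j$-large. Suppose $\sigma(Q)=\sigma(B_j)$. If $|Q|\ge|B_j'|$, then $Q$ and $B_j'\ni\theta$ would be separated, and $B_j$ would have order at least $\sigma(B_j)+1$. So $|Q|<|B_j'|$, and $Q$ is not $(j+1)$-large. This proves \eqref{square}.

By (ii), the last term of \eqref{freeze} for $B=B_j$ is $O(\sqrt{K\mathcal E(B_j)})=O(\lambda_j/\sqrt{C_1})$. The Whitney windows inside $\omega_s$ contain no significant window, so they obey the same bound in total. The other Whitney windows have length at least $|\omega_s|/1000$.

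On each side of $\theta$, let $G_k$ be the sum of $G_Q$ over these other windows of length $2^k$. Let $\Lambda_k$ be a large constant times the sum of the corresponding $\Lambda_Q$, and define $\Sigma_k,S_k$ as in Lemma \ref{goodl}. The windows contained in $B_j$ form an initial segment on each side. Hence \eqref{freeze} and \eqref{square} show, for large $C_1$, that for each $j<m_1$ there are a side and a $k$ with
\begin{equation}\label{event}
\|\Sigma_k\|\ge\lambda_j/4,\qquad S_k\le C\lambda_j/\sqrt{C_1}\qquad\text{at }z .
\end{equation}
At least half of the indices $j$ use the same side.

\emph{Step 4: such points are rare.} Fix the tile $s$ and the side. The functions $G_k$ and $\Lambda_k$ now depend only on the point. By \eqref{bern}, they satisfy the hypotheses of Lemma \ref{goodl} along every line of slope $\theta$, with $2^{k_0}\sim|\omega_s|$.

Round the numbers $\lambda_j/4$ in \eqref{event} down to powers of $2$. They then lie in $[n^{-2}e_s,n^{15}e_s]$, so there are $O(n^{17})$ possible sets of them. By Lemma \ref{goodl} and Fubini's theorem, the points for which Step 3 selects $s$ lie in a set of measure at most
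\[
Cn^{17+2\gamma}\big(Ce^{-c\sqrt{C_1}}\big)^{m_1/2}|s| .
\]
This is at most $n^{-A_1-30}|s|$ if $C_1$ is large, because $\sqrt{C_1}/\log C_1\to\infty$. At these points $|F|\lesssim n^2e_*\le n^{14}e_s$. Summing over $s$ gives the last term of \eqref{ann}. $\Box$

\section{Summing over all annuli to finish the proof}

We now prove Proposition \ref{key}. Let $Z_w$ be the set of points $z=(t,y)$ with
\[
N<H_w\le2N,\qquad\mathcal B_w\le\min\big(1,\tfrac12|\psi_w*h|\big),\qquad\{t\}\times(y-w,y+w)\not\subset O .
\]
Where the first condition holds and the second fails, $|\psi_w*h|^2\lesssim N^2\mathcal B_w$. Where the third fails, apply the second bound in \eqref{carl} to the components of the vertical sections of $O$. By Lemma \ref{error} and \eqref{O}, these points contribute $O(N^{5-A_1}\|h\|_1)$ in total.

On $Z_w$ we have $|\psi_w*h|\le2\sum_\mu|F_w^\mu|$, where $F_w^\mu$ is the sum of $F_s$ over the tiles in $\mathcal S_\mu$ of width $w$. By Minkowski's inequality, it suffices to show
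\begin{equation}\label{goal}
\Big(\sum_\mu\mathcal J_\mu^{1/2}\Big)^2\lesssim N^\epsilon\iint_Xh+N^{-A}\|h\|_1,\qquad\mathcal J_\mu:=\sum_w\iint_{Z_w}|F_w^\mu|^2 .
\end{equation}

By \eqref{err} and Lemma \ref{typical}, Proposition \ref{annulus} applies on $Z_w$ with $K=n^{10\gamma}$ and $\sigma=10\eta\log_2n$. Our choice of $\eta$ gives $C_1^\sigma\le n^{\epsilon_1}$. For a tile of width $w$, put $\varrho_s:=|Z_w\cap\{d_s\le n^\gamma\}|/|s|\lesssim n^{2\gamma}$. Summing over all widths,
\begin{equation}\label{Jmu}
\mathcal J_\mu\le n^{3\epsilon_1}\sum_{s\in\mathcal S_\mu}\varrho_s\,e_s^2|s|+n^{-A_1}\sum_{s\in\mathcal S_\mu}e_s^2|s| .
\end{equation}

{\bf The energy of the tiles.} For each line $\ell$ of each tube $R$, let a set $\Gamma_\ell\subset I_R$ be given, depending measurably on $\ell$. Let $\mathcal S'\subset\mathcal S_\mu$ consist of tiles $s$ such that $I_s\subset\Gamma_\ell$ for every line $\ell$ of $s$. We claim that
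\begin{equation}\label{en}
\sum_{s\in\mathcal S'}e_s^2|s|\lesssim\mu\Big(N^{7\gamma}\int|\Gamma_\ell|\,d\ell+N^{-A_1}\|h\|_1\Big).
\end{equation}
Fix $t$ and $\omega$, and keep in $h_{\omega,w}(t,\cdot)$ only the lines with $t\in\Gamma_\ell$. This does not change $g_s$ for $s\in\mathcal S'$. By (P2), Lemma \ref{energy} applies with $\lambda=\mu$. Sum over $\omega$ using (P3), integrate in $t$, and use Lemma \ref{kappa}. This proves \eqref{en}. With $\Gamma_\ell=I_R$ we obtain in particular
\begin{equation}\label{en2}
\sum_{s\in\mathcal S_\mu}e_s^2|s|\lesssim\mu N^{7\gamma}\|h\|_1 .
\end{equation}

{\bf Large and small $\mu$.} By \eqref{en2}, the last term of \eqref{Jmu} is $O(n^{2-A_1}\|h\|_1)$. Its square root is summable over all $\mu$, with an acceptable total. If $\mu>N^{20\gamma}$, the first term vanishes by Lemma \ref{typical}(b). If $\mu<N^{-A_1}$, then $n=N/\mu$, and the first term is
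\[
O(n^{4\epsilon_1}\mu\|h\|_1)=O(N\mu^{1/2}\|h\|_1).
\]
These classes contribute $O(N^{1-A_1/2}\|h\|_1)$ to \eqref{goal}.

{\bf The remaining classes.} There are $O(\log N)$ values $N^{-A_1}\le\mu\le N^{20\gamma}$, and for them $n\le N^{A_1+1}$. The tiles with $\varrho_s\le N^{-A_1}$ are handled by \eqref{en2}. Split the others into $O(\log N)$ groups with $\varrho_s\sim\varrho$.

For a line $\ell$ of a tube $R$, put
\[
\Xi_\ell:=\{t:\ \dist(t,I_R)\le L^{-1/2}|I_R|,\ (t,\ell(t))\in X\}.
\]
Then $\int|\Xi_\ell|\,d\ell\lesssim\iint_Xh+L^{-1/2}\|h\|_1$.

Let $\ell$ be a line of $s$, and let $z=(t,y)\in Z_w$ satisfy $d_s(z)\le n^\gamma$. Then $|\ell(t)-y|\lesssim n^\gamma w$ and $H_w(z)>N$, so $Mh(t,\ell(t))\gtrsim Nn^{-\gamma}$. Together with (P1), this shows that $t\in\Xi_\ell$. The set of such $t$ has measure $\gtrsim\varrho n^{-\gamma}T$ and lies within $n^\gamma T$ of $I_s$. Hence
\[
I_s\subset\Gamma_\ell:=\{t\in I_R:M\one_{\Xi_\ell}(t)\ge c\varrho n^{-2\gamma}\},\qquad|\Gamma_\ell|\lesssim n^{2\gamma}\varrho^{-1}|\Xi_\ell| .
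\]
Apply \eqref{en} to each group and sum over $\varrho$. The first term of \eqref{Jmu} is then at most a constant times
\[
n^{3\epsilon_1+10\gamma}\mu\Big(\iint_Xh+N^{-A_1/2}\|h\|_1\Big)\le N^{\epsilon/2}\Big(\iint_Xh+N^{-A_1/2}\|h\|_1\Big).
\]
Summing over these $\mu$ gives \eqref{goal}. This completes the proof of Proposition \ref{key}, and with it the proof of Theorem \ref{main}. $\Box$

\end{document}
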